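\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\p}{\partial}

\begin{document}
\title[Sharp symmetry range for Hardy-Sobolev-Maz'ya inequalities]{On the sharp symmetry range for Hardy-Sobolev-Maz'ya inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Write $x=(y,x'')\in\R^k\times\R^{n-k}$ with $2\le k\le n-1$. For $2<q<\frac{2n}{n-2}$, $a>1-\frac k2$ and $b=a+\frac{n-2}2-\frac nq$, Maz'ya's inequality reads
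$$\big\||y|^a\nabla f\big\|_{L^2(\R^n)}^2\ge C_a\big\||y|^bf\big\|_{L^q(\R^n)}^2 .$$
We prove, in every dimension and codimension, that its extremals are cylindrically symmetric if and only if the symmetric solution is linearly stable. This happens exactly for $a\le a_*(n,k,q)$. In that range we find all the extremals and the best constant in terms of one ordinary differential equation. This gives also the best constant for a family of anisotropic Caffarelli-Kohn-Nirenberg inequalities of Li and Yan.
\end{abstract}
\maketitle

\noindent{\footnotesize {\bf 2020 MSC:} {\sl 26D10, 35A23, 35B06, 35J61, 46E35}}

\noindent{\footnotesize {\bf Keywords:} {\sl Hardy-Sobolev-Maz'ya inequality, anisotropic Caffarelli-Kohn-Nirenberg inequality, best constant, symmetry breaking, total positivity}}

\section{Introduction}

In their work on singular Navier-Stokes flows, Li-Yan \cite{LY,LY2} were led to Hardy and Caffarelli-Kohn-Nirenberg inequalities whose weights involve the distance to a line. Let $x=(y,x'')\in\R^k\times\R^{n-k}$, so that a line corresponds to $k=n-1$. A basic family of such estimates is
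\begin{equation}\label{LY}
\big\||x|^\gamma|y|^a\nabla f\big\|_{L^2(\R^n)}^2\ge C\big\||x|^\gamma|y|^bf\big\|_{L^q(\R^n)}^2,\quad\forall\;f\in C_c^1(\R^n),\qquad b=a+\frac{n-2}2-\frac nq .
\end{equation}
For $q=2$ this is a Hardy inequality, and its best constant was computed by Huang-Ye \cite{HY} and Musina-Nazarov \cite{MN}. The problem is then linear, so functions of $(|y|,x'')$ are enough to detect the best constant. For $q>2$ this symmetry can be broken, and one has first to decide when it holds.

We settle this question for $\gamma=0$. Throughout the paper,
\begin{equation}\label{cond}
2\le k\le n-1,\qquad 2<q<\frac{2n}{n-2},\qquad a>1-\frac k2 .
\end{equation}
The last condition is the one under which the case $q=2$ holds. Let $C_a$ be the best constant in Maz'ya's inequality \cite[Section 2.1.7]{Ma}
\begin{equation}\label{Maz}
\int_{\R^n}|y|^{2a}|\nabla f|^2dx\ge C_a\Big(\int_{\R^n}|y|^{bq}|f|^qdx\Big)^{\frac2q},
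\end{equation}
where $f$ belongs to the completion of $C_c^1(\R^n)$ with respect to the left hand side. In terms of $|y|^af$, this is the Hardy-Sobolev-Maz'ya inequality for $-\Delta+a(a+k-2)|y|^{-2}$, and $a(a+k-2)$ takes every value larger than $-\frac{(k-2)^2}4$. We call $f$ {\sl cylindrically symmetric} if it depends only on $|y|$ and $x''$, and we denote by $C_a^*\ge C_a$ the best constant among such functions. The following is known, see \cite{BT,TT,Mu,GM2} for the existence and Gazzini-Musina \cite{GM} for the rest.

\smallskip\noindent
{\bf Theorem A.} {\it Under \eqref{cond}, $C_a$ is attained. The extremals are cylindrically symmetric if $a\le0$, and they are not if $\big(a+\frac{k-2}2\big)^2\ge\frac{k-1}{q-2}$.}

\smallskip
For a point singularity, that is $k=n$, the analogous gap was closed by Dolbeault-Esteban-Loss \cite{DEL}: the extremals are radial as long as the radial solution is linearly stable, which means up to the curve found by Felli-Schneider \cite{FS}. Their proof rests on the fact that the radial solution is an Aubin-Talenti function in a fictitious dimension. For $k<n$ this structure is lost, and no general formula is known for the symmetric solution or for its stability threshold.

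To state our result, set
\begin{equation}\label{par}
m=n-k+1,\quad N=\frac{2q}{q-2}>n,\quad \alpha=a+\frac{n-2}2,\quad\lambda=\alpha(\alpha-m+1),\quad\lambda_0=\frac{N(N-2)}4 .
\end{equation}
Let $Q=Q(r)$ be a radial function on the hyperbolic space $\HH^m$ such that
\begin{equation}\label{Q}
-Q''-(m-1)\coth r\,Q'+\lambda Q=\lambda_0Q^{q-1},\qquad Q>0,\quad Q'\le0,\quad Q\in H^1(\HH^m).
\end{equation}
It exists and is unique, see Mancini-Sandeep \cite{MS} and Proposition \ref{P1} below. Define
$$f_a(x)=|y|^{-\alpha}Q(r)\quad\mbox{with }\cosh r=\frac{1+|x|^2}{2|y|},$$
and let $-\mu(a)$ be the lowest eigenvalue of $-\Delta_{\HH^m}+\lambda-(q-1)\lambda_0Q^{q-2}$. As $k-1$ is the first positive eigenvalue of $\Sp^{k-1}$, the linear stability of $f_a$ means that $\mu(a)\le k-1$.

\begin{thm}\label{main}
Assume \eqref{cond}. The function $\mu$ is continuous and strictly increasing, and there is a unique $a_*=a_*(n,k,q)$ with $\mu(a_*)=k-1$.
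\begin{itemize}
\item[(i)] If $a\le a_*$, the extremals of \eqref{Maz} are exactly the nonzero multiples of $f_a$, up to dilations and translations in $x''$. In particular,
\begin{equation}\label{best}
C_a=C_a^*=\lambda_0\Big(|\Sp^{k-1}|\,|\Sp^{n-k}|\int_0^\infty Q^q\sinh^{n-k}r\,dr\Big)^{1-\frac2q}.
\end{equation}
\item[(ii)] If $a>a_*$, then $C_a<C_a^*$, so no extremal is cylindrically symmetric.
\end{itemize}
Moreover, $\alpha_*=a_*+\frac{n-2}2$ satisfies
\begin{equation}\label{bounds}
\frac{n-k+\sqrt{(n-k)^2+4(k-1)\frac{q+2}{q-2}}}{q+2}<\alpha_*<\min\Big\{\frac2{q-2},\ \frac{n-k}2+\sqrt{\frac{k-1}{q-2}}\Big\}.
\end{equation}
\end{thm}

The theorem includes the case $n=3$, $k=2$ of a line in $\R^3$, which is the geometry of \cite{LY}. Cora-Musina-Nazarov \cite{CMN} showed that the factor $|x|^\gamma$ does not change the best constant when $\gamma\ge0$. Hence we obtain the following consequence.

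\begin{cor}\label{cor}
Assume \eqref{cond} and $\gamma\ge0$. The best constant in \eqref{LY} is equal to the right hand side of \eqref{best} if and only if $a\le a_*$.
\end{cor}

Let us describe the proof. Put $d=k-1$. The metric $|y|^{-2}dx^2$ identifies $\{y\ne0\}$ with $M=\HH^m\times\Sp^d$, and $u=|y|^\alpha f$ turns \eqref{Maz} into
\begin{equation}\label{PS}
\cE(u):=\int_M|\nabla u|^2+\lambda u^2\ge C_a\|u\|_{L^q(M)}^2,\quad\forall\;u\in H^1(M).
\end{equation}
This hyperbolic point of view is that of \cite{CFMS,MS}. An extremal which is not symmetric depends on two variables, a distance $r$ in $\HH^m$ and a coordinate function $z$ on $\Sp^d$. For $a=a_*$, we use the first eigenfunction of the linearized operator to build an identity of Kazdan-Warner type \cite{KW} for $U=u/Q$. It has the form
\begin{equation}\label{KW0}
\int_MQ^2(1-z^2)\big[\beta_1(r)\,zU_z^2-\beta_2(r)\,U_rU_z\big]=0 .
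\end{equation}
Although $\beta_1,\beta_2$ are not explicit, a count of sign changes shows that $0\le\beta_2<\beta_1$. On the other hand, we prove that $u$ is convex in $z$ and totally positive of order two \cite{Ka}, in the sense that $(\log u)_{rz}\le0$. The latter property comes from the second variation, used on $M\times M$ together with the Efron-Stein inequality \cite{ES}. These facts imply that the integral in \eqref{KW0} over each sphere $\{r={\rm const}\}$ of the factor $\Sp^d$ is positive, which is absurd. The total positivity shows also that $C_a/C_a^*$ is nonincreasing in $a$, and this takes care of $a<a_*$.

\begin{Rem}
For $a=0$, the symmetry follows from rearrangement \cite{SSW}, and Lin-Ma \cite{LM} found the extremals of the $L^p$ inequality with the weight $|y|^{-1}$. Symmetry questions for mixed weights are considered by Bao-Chen \cite{BC}. For $k=n$, the theorem of \cite{DEL} has recently been extended to $L^p$ gradients by Fan-Li-Zhang \cite{FLZ}.
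\end{Rem}

\section{Proof of Theorem \ref{main}}

We fix first the notation for the whole paper. Besides \eqref{par} and $d=k-1$, let
$$p=q-1,\quad\kappa=\frac{2\alpha}{N-2},\quad j=\frac{m-1}{N-1},\quad D=(N-2)\kappa-m+1=2a+k-2,\quad\Lambda=\frac{4\lambda}{N-2}.$$
Then $N>m+d$, $D>0$, $0<j<\min(\kappa,1)$, $(p-1)\lambda_0=N$ and $\Lambda=(N-2)\kappa^2-2(m-1)\kappa$. As $4\lambda=D^2-(m-1)^2$, the form $\cE$ is coercive, and $\lambda$ increases with $a$. We write
$$s=\sinh r,\quad c=\cosh r,\quad T=\coth r,\quad\zeta=\tanh^2r,\quad h=(m-1)T,$$
and, with the same change of unknown as in \cite{DEL},
$$v=Q^{-\frac2{N-2}},\qquad t=\frac{v'}v,\qquad W=s^{m-1}v^{2-N},\qquad\cL=\frac1W\p_rW\p_r=\p_r^2+\big[h-(N-2)t\big]\p_r .$$
The equation \eqref{Q} becomes
\begin{equation}\label{v}
\cK[v]:=2v(v''+hv')-Nv'^2+\Lambda v^2=N,\quad\mbox{i.e.}\quad 2t'+2ht-(N-2)t^2+\Lambda=\frac N{v^2}.
\end{equation}
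Let $Q\varphi>0$ be the first eigenfunction which defines $\mu=\mu(a)$. Then
\begin{equation}\label{phi}
\cL\varphi=\Big(\mu-\frac N{v^2}\Big)\varphi,\qquad\cL t=\Big(\frac{m-1}{s^2}-\frac N{v^2}\Big)t .
\end{equation}
The second equation is the derivative of \eqref{v}, and it shows that $t>0$ for $r>0$.

An extremal of \eqref{PS} does not change sign. We always normalize it as a positive solution of
\begin{equation}\label{EL}
-\Delta u+\lambda u=Vu\quad\mbox{in }M,\qquad V=\lambda_0u^{p-1}.
\end{equation}
Any positive $H^1$ solution of \eqref{EL} is smooth and tends to $0$ at infinity, and $|\nabla^iu|\le C_iu$ by Harnack's inequality. By coercivity, we can compare it outside a compact set, first with $e^{-(\alpha-\epsilon)r}$ and then with $e^{-\alpha r}(1\pm e^{-\epsilon r})$. This gives $u\asymp e^{-\alpha r}$. Moreover $Q$ and $\varphi$ solve linear equations with exponentially convergent coefficients. So as $r\to\infty$,
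\begin{equation}\label{asy}
v\asymp e^{\kappa r},\quad t\to\kappa,\quad t'\to0,\quad W\asymp e^{-Dr},\quad\varphi\asymp e^{-\ell r},\quad\frac{\varphi'}\varphi\to-\ell,
\end{equation}
where $\ell>0$ is given by $\ell(\ell+D)=\mu$.

Theorem \ref{main} will follow from three propositions, proved in sections 3 to 5.

\begin{prop}\label{P1}
{\rm(i)} The problem \eqref{Q} has a unique solution. It realizes $C_a^*$, and it depends continuously on $a$ in $H^1(\HH^m)$.

{\rm(ii)} Let $Z>0$ and $K$ be smooth radial functions on $\HH^m$, with $Z,Z^{-1},Z',K$ bounded. If $-\cL Z=\lambda_0v^{-2}(KZ^p-Z)$ and $K'\le0$, then $Z'\le0$.

{\rm(iii)} The function $\mu$ is continuous and strictly increasing. It takes the value $d$ at a point $a_*$ which satisfies \eqref{bounds}. For $a=a_*$, the function $t$ is increasing and $\ell<\kappa<1<D+\ell$.
\end{prop}

\begin{prop}\label{P2}
Let $a=a_*$, $A(r)=v(r)\int_0^r\varphi v^{-1}$ and $B=(N-1)A'-hA$. Then
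$$0\le B'-dA<B-dA'\quad\mbox{in }(0,\infty).$$
\end{prop}

\begin{prop}\label{P3}
Let $u$ be an extremal of \eqref{PS}. Then $u=u(r,z)$, where $r$ is the distance to a point of $\HH^m$ and $z=\theta\cdot\theta_0$ for some $\theta_0\in\Sp^d$. Either $u=Q$, or else
\begin{equation}\label{shape}
u_z>0,\qquad u_{zz}>0,\qquad(\log u)_{rz}\le0,\qquad\frac{zu_z}u\ \mbox{ is nondecreasing in }z\in[0,1].
\end{equation}
If $\ell'>0$ and $\ell'(\ell'+D)<d$, then $U=u/Q$ satisfies $|\nabla_\theta U|+|\nabla_\theta U_r|\le Ce^{-\ell'r}$.
\end{prop}

Let now $u\ne Q$ be an extremal as in Proposition \ref{P3}. The quotient $U=u/Q$ also has the properties \eqref{shape}. The functions $U$, $U^{-1}$, $\nabla U$ are bounded, and
\begin{equation}\label{U}
-\cL U-\Delta_\theta U=\lambda_0v^{-2}(U^p-U).
\end{equation}
Denote by $\langle F\rangle$ the mean value of $F$ over $\Sp^d$. We need a second mean value, $\widehat F=\frac{d+1}d\langle(1-z^2)F\rangle$. Since $\Delta_\theta z^2=2-2(d+1)z^2$, integration by parts gives
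\begin{equation}\label{means}
\widehat{zF_z}=(d+1)\big(\langle F\rangle-\widehat F\big),\qquad\widehat{\Delta_\theta F}=2(d+1)\big(\langle F\rangle-\widehat F\big).
\end{equation}
Put $\overline U=\langle U\rangle$. The strict convexity of $U$ implies $\widehat{zU_z}>0$, so $\overline U>\widehat U$. As $U_r/U$ is nonincreasing in $z$ and $U$ is increasing in $z$, Chebyshev's inequality shows that
$$\overline K=\langle U^p\rangle/\overline U^p\quad\mbox{and}\quad\widehat K=\widehat{U^p}/\widehat U^p$$
are nonincreasing in $r$. Taking the mean of \eqref{U} and using Proposition \ref{P1} (ii), we get
\begin{equation}\label{Ubar}
\overline U'\le0 .
\end{equation}
For the second mean value we have a weaker estimate.

\begin{lem}\label{L1}
If $a=a_*$, then $\widehat U'\le\widehat{zU_z}$.
\end{lem}

\begin{proof}
Let $\mathcal A=-\cL+2d+2-Nv^{-2}$. This operator is coercive in $L^2(Wdr)$, since $\mathcal A\varphi=(d+2)\varphi$. Let $\delta$ be the finite energy solution of $\mathcal A\delta=v^{-2}$. As $v^{-2}\le C\varphi$, we have $0<\delta\le C\varphi$, and $\delta'$ is bounded. We claim that
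\begin{equation}\label{delta}
0\le-\delta'/\delta\le2t .
\end{equation}
By \eqref{v}, $\mathcal A\psi=v^{-2}f$ for each of the pairs
$$(\psi,f)=\big(1,\ (2d+2)v^2-N\big),\qquad(\psi,f)=\big(v^{-2},\ 2d+2-\Lambda-(N+2)t^2\big).$$
The function $W\delta^2(\psi/\delta)'$ vanishes at $0$ and at $\infty$, and its derivative is $W\delta v^{-2}(\psi/\delta-f)$. For the second pair, $f$ is decreasing. On a maximal interval where $(\psi/\delta)'>0$, the factor $\psi/\delta-f$ would be increasing, so $W\delta^2(\psi/\delta)'$ could not rise from zero and return to zero. Hence $v^{-2}/\delta$ is nonincreasing. In the same way, the first pair shows that $1/\delta$ is nondecreasing. This proves \eqref{delta}.

Fix $r_0>0$. Let $\eta(r)=\overline U(r_0)-\widehat U(r)$ and $Y=W\delta^2(\eta/\delta)'$. Then $Y$ vanishes at $0$ and at $\infty$. By \eqref{U} and \eqref{means},
\begin{equation}\label{Y}
Y'=W\delta\Big[\frac{\widehat U\Sigma}{v^2}+(2d+2)\big(\overline U-\overline U(r_0)\big)\Big],\qquad\Sigma=\lambda_0\big(\widehat K\widehat U^{p-1}-1\big)+\Big(N+\frac1\delta\Big)\frac\eta{\widehat U}.
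\end{equation}
Suppose that $Y(r_0)<0$, and let $I\ni r_0$ be the maximal interval where $Y<0$. We have $\eta\ge\overline U-\widehat U>0$ for $r\ge r_0$, and $\eta/\delta$ decreases in $I$. So $\eta>0$ in $I$, and $\widehat U'=-\eta'>0$ in $I$ by \eqref{delta}. At a zero of $\Sigma$ in $I$ we have $\widehat K\widehat U^{p-1}<1$, hence
$$\Sigma'<N\frac{\widehat U'}{\widehat U}+N\Big(\frac\eta{\widehat U}\Big)'+\Big(\frac\eta{\delta\widehat U}\Big)'<0 .$$
Therefore either $\Sigma\le0$ in $I\cap[r_0,\infty)$, or $\Sigma>0$ in $I\cap(0,r_0]$. By \eqref{Y} and \eqref{Ubar}, we get $Y\le Y(r_0)$ on the whole of $[r_0,\infty)$ in the first case, and on the whole of $(0,r_0]$ in the second. Both are impossible. So $Y(r_0)\ge0$, and at $r_0$,
$$\widehat U'\le-\frac{\delta'}\delta(\overline U-\widehat U)\le\frac{2t}{d+1}\widehat{zU_z}\le\widehat{zU_z},$$
because $t<\kappa<1$ and $d\ge1$.
\end{proof}

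\medskip
{\bf Case $a=a_*$.} Assume that there is an extremal $u\ne Q$. Consider the following functions of $r$:
$$G=\big\langle z(1-z^2)U_z^2\big\rangle,\quad J=\big\langle(1-z^2)U_rU_z\big\rangle,\quad P=\big\langle zU_r^2\big\rangle,\quad\Phi=\lambda_0\Big\langle z\Big(\frac{U^q}q-\frac{U^2}2\Big)\Big\rangle .$$
We have $G>0$, because $U_z$ is positive and strictly increasing. Let $\Theta=\widehat{zU_z}/\widehat U>0$. By \eqref{shape}, $zU_z-\Theta U$ changes sign once in $z$, from $-$ to $+$, and its second mean value is zero. Since $U_z$ is increasing, it follows that $\Theta\,\widehat{UU_z}\le\widehat{zU_z^2}$. Chebyshev's inequality for $U_r/U$ and $U_z$, together with Lemma \ref{L1}, gives
$$\widehat{U_rU_z}\le\frac{\widehat U'}{\widehat U}\,\widehat{UU_z}\le\Theta\,\widehat{UU_z}\le\widehat{zU_z^2}.$$
In other words,
\begin{equation}\label{JG}
J\le G .
\end{equation}

Next, multiply \eqref{U} successively by $\nabla_\theta z\cdot\nabla_\theta U$, $zU_r$ and $zU$, and take the mean over $\Sp^d$. Since the Hessian of $z$ is $-z$ times the metric, we find
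\begin{align*}
-\frac{(WJ)'}W+\frac d2P+\Big(\frac d2-1\Big)G&=\frac{d\,\Phi}{v^2},\\
-\frac12P'-\frac{W'}WP+J+\frac12G'&=\frac{\Phi'}{v^2},\\
-\frac12\Big(\cL+\frac N{v^2}-d\Big)\langle zU^2\rangle+P+G&=\frac{q\,\Phi}{v^2}.
\end{align*}
Multiply these equations by $WB/d$, $-WA$ and $-\frac{N-2}2W\varphi$ respectively, add them, and integrate by parts over $(0,\infty)$.

There is no boundary term at $0$, as $W(0)=0$. At infinity $A,B=O(e^{\kappa r})$. By Proposition \ref{P3} and $\langle z\rangle=0$, the functions $G,J,P,\Phi,\langle zU^2\rangle,\langle zU^2\rangle'$ are $O(e^{-\ell'r})$ for any $\ell'<\ell$. As $\kappa<D+\ell$, the boundary terms vanish there too.

The term $\langle zU^2\rangle$ disappears by \eqref{phi}, because $\mu=d$. Using $A'-tA=\varphi$ and $B+hA=(N-1)A'$, the coefficients of $Wv^{-2}\Phi$ and of $WP$ are
$$B+A'+(h-Nt)A-N\varphi=0,\qquad\frac{B-A'+hA-(N-2)tA}2-\frac{N-2}2\varphi=0 .$$
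The coefficients of $WG$ and $WJ$ are $A'-B/d$ and $B'/d-A$. We arrive at the identity announced in \eqref{KW0}:
\begin{equation}\label{KW}
\int_0^\infty W\big[(B-dA')G-(B'-dA)J\big]dr=0 .
\end{equation}
By Proposition \ref{P2} and \eqref{JG}, the integrand is positive. This contradiction proves (i) for $a=a_*$.

\medskip
{\bf Case $a<a_*$.} Let $u\ne Q$ be an extremal, for an arbitrary value of $a$. By Chebyshev's inequality and \eqref{Ubar}, $\langle UU_r\rangle/\langle U^2\rangle\le\overline U'/\overline U\le0$. So $\langle U^2\rangle$ and $Q^{p-1}$ are both nonincreasing in $r$. The ground state representation and Chebyshev's inequality in $r$ yield
\begin{equation}\label{ratio}
\frac{\cE(u)}{\|u\|_2^2}=\frac{\int_MQ^2|\nabla U|^2+\lambda_0Q^{p+1}U^2}{\int_MQ^2U^2}>\frac{\lambda_0\int_MQ^{p+1}}{\int_MQ^2}=\frac{\cE(Q)}{\|Q\|_2^2}.
\end{equation}
As functions of $\lambda$, $C_a$ and $C_a^*$ are positive and concave. At each point of differentiability, $\p_\lambda\log C_a=\|u\|_2^2/\cE(u)$ for every extremal $u$. By Proposition \ref{P1} (i), $C_a^*$ is of class $C^1$, with $\p_\lambda\log C_a^*=\|Q\|_2^2/\cE(Q)$. Thus \eqref{ratio} shows that $C_a/C_a^*\le1$ is nonincreasing. It equals $1$ at $a_*$, so $C_a=C_a^*$ for all $a\le a_*$. For $a<a_*$ the two derivatives therefore exist and agree, and \eqref{ratio} excludes any extremal $u\neq Q$.

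Finally, the centre of $Q$ is moved in $\HH^m$ by dilations and by translations in $x''$, and \eqref{best} follows from $\cE(Q)=\lambda_0\|Q\|_q^q$. This proves (i).

\medskip
{\bf Case $a>a_*$.} The function $\psi=Q\varphi z$ is orthogonal to $Q^p$, and
$$\cE(\psi)-p\lambda_0\int_MQ^{p-1}\psi^2=(d-\mu)\|\psi\|_2^2<0 .$$
So $Q$ is not a local minimizer of $\cE(u)/\|u\|_q^2$, and $C_a<C_a^*$. \qed

\section{Proof of Proposition \ref{P1}}

We begin with a comparison lemma, valid for any solution $Q$ of \eqref{Q}. The function $R$ in its proof is a generalized Pohozaev function, of the kind used in \cite{MS,SW}.

\begin{lem}\label{L2}
Let $\tilde v>0$ be smooth in $(0,\infty)$ and $Y=v\tilde v'-\tilde vv'$. Assume that $Y\ne0$ in an open interval $I\subset(0,\infty)$, and that $s^{-j}Y\to0$ at both ends of $I$. Then $Y\,\cK[\tilde v]'<0$ at some point of $I$.
\end{lem}

\begin{proof}
Let $X=(N-1)v''-hv'$, define $\tilde X$ from $\tilde v$ in the same way, and set
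\begin{equation}\label{omega}
\omega=\omega_\infty-\frac{Nj(N-m)}{s^2},\qquad\omega_\infty=Nj(m-1)+(N-1)\Lambda=\frac{N-1}{N-2}(D^2-j^2).
\end{equation}
From $\frac12\cK[\tilde v]'=\tilde v\big(\tilde v'''+h\tilde v''+(h'+\Lambda)\tilde v'\big)-\tilde v'\tilde X$ we obtain
\begin{equation}\label{X}
\big(s^{Nj}\tilde v^{1-N}\tilde X\big)'=s^{Nj}\tilde v^{-N}\Big(\frac{N-1}2\cK[\tilde v]'-\omega\tilde v\tilde v'\Big).
\end{equation}
The same holds for $v$, with $\cK[v]'=0$.

We claim that $R=(N-2)X/v-\omega$ is positive. The set $\{\omega\le0\}$ is an interval starting at $0$. On it, \eqref{X} gives $X>0$, hence $R>0$. On the remaining half line, if there is one,
$$\big(s^{Nj}v^{2-N}R\big)'=-(s^{Nj}\omega)'v^{2-N}<0 .$$
Since $R\to N(m-1)(\kappa-j)>0$ at infinity by \eqref{asy}, the claim follows.

Consider now
$$H=s^{Nj}\tilde v^{1-N}\Big(\tilde X-\frac{\tilde v}vX\Big)=(N-1)s^{(N+1)j}\,\frac{\tilde v^{1-N}}v\,(s^{-j}Y)' .$$
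Using \eqref{X} for $v$ and $\tilde v$, we get
$$H'=s^{Nj}\tilde v^{-N}\Big(\frac{\tilde v}vRY+\frac{N-1}2\cK[\tilde v]'\Big).$$
Say $Y>0$ in $I$. Then $H$ is positive at some point of $I$ and negative at a later one. So $H'<0$ somewhere in $I$, and $\cK[\tilde v]'<0$ there. The case $Y<0$ is symmetric.
\end{proof}

We prove (ii) first. The function $\tilde v=vZ^{-2/(N-2)}$ satisfies $\cK[\tilde v]=NK$. As $(WZ')'=O(Wv^{-2})$ and $WZ'\to0$ at infinity, we have $Z'=O(v^{-2})$. So $Y$ is bounded, and $Y=O(r)$ near $0$. By Lemma \ref{L2}, the set $\{Y<0\}$ is empty, which means that $Z'\le0$.

For (i), symmetrization and the compact embedding of the radial functions of $H^1(\HH^m)$ into $L^q$ give a solution of \eqref{Q} which realizes $C_a^*$, see \cite{MS}. By (ii) with $K=1$, the quotient of two solutions is nonincreasing, and so is its inverse. It is therefore constant, and equal to $1$ by the equation. Uniqueness and the same compact embedding give the continuity of $a\mapsto Q$ in $H^1$. Then $Q^{q-2}$ is continuous in $L^{q/(q-2)}$, so $\mu$ is continuous.

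We will use several times the following observation.
\begin{itemize}
\item[(S)] {\it If a function vanishes at both ends of an interval, and its derivative is the product of a positive function and a strictly decreasing one, then it is positive inside.}
\end{itemize}
For instance, (S) applied to $-W\varphi'$ gives $\varphi'<0$.

\begin{lem}\label{L3}
Let $\kappa<1$. Then $\rho=Tt$ is strictly increasing, $t^2+v^{-2}<\kappa^2$, and
\begin{equation}\label{mu0}
\mu<\kappa(\kappa+D)=(N-1)\kappa(\kappa-j)<N-m .
\end{equation}
\end{lem}

\begin{proof}
Regard $v$ as a smooth function of $c\in[1,\infty)$, and denote $d/dc$ by a dot. Then $\rho=c\dot v/v$, and differentiation of \eqref{v} gives
\begin{equation}\label{conc}
\frac d{dc}\big(s^{m+2}v^{1-N}\ddot v\big)=(N-m)s^mv^{1-N}\dot v\,(\rho-\rho_*),\qquad c\dot\rho=\rho(1-\rho)+\frac{c^2\ddot v}v .
\end{equation}
Here $\rho_*=\frac{m+\Lambda}{N-m}$, and $\rho_*<1$ because $N-2m-\Lambda=(1-\kappa)(D+N-m-1)>0$.

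Suppose that $\ddot v>0$ on a maximal interval. The function $s^{m+2}\ddot v$ vanishes at its left end, so $\rho>\rho_*$ at some point of the interval. By the second formula in \eqref{conc}, this inequality persists to the right. By the first one, the interval is then unbounded. So $v$ is convex and increasing for large $c$, which contradicts $v\asymp c^\kappa$. Hence $\ddot v\le0$.

Now \eqref{conc} gives $\rho\le\rho_*<1$ at $c=1$. As $v-c\dot v$ is nondecreasing, it is positive. Therefore $v/c$ and $v\dot v/c=\rho v^2/c^2$ are strictly decreasing. From the equation of $t$ in \eqref{phi} we deduce
$$(W\zeta\rho')'=\frac{W\zeta\rho}{v^2}\Big[\big(2+(N-2)\rho\big)\frac{v^2}{c^2}-N\Big],\qquad\big(W(t'-v^{-2})\big)'=\frac{Wh}{v^2}\Big(\frac{\rho v^2}{c^2}-1\Big).$$
By (S), $\rho'>0$ and $t'>v^{-2}$. So $t^2+v^{-2}$ increases to $\kappa^2$. Finally, by \eqref{v},
$$\Big(\cL+\frac N{v^2}\Big)\frac1v=\frac{N(t^2+v^{-2})+\Lambda}{2v}<\frac{\kappa(\kappa+D)}v .$$
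Integration against $W\varphi$ gives the first inequality in \eqref{mu0}. The second one follows from $j<\kappa<1$.
\end{proof}

It remains to prove (iii). Let $a_1<a_2$, and use the corresponding indices. In the equation for $a_1$, the function $\cK[v_2]=N-(\Lambda_2-\Lambda_1)v_2^2$ is decreasing, and $t_2>t_1$ near infinity. So $t_2\ge t_1$ everywhere by Lemma \ref{L2}. For any function $\psi$, \eqref{v} gives
$$v^2\Big(\cL+\frac N{v^2}\Big)\frac\psi{v^2}=\psi''+h\psi'+\Lambda\psi+(N+2)\,t\,(t\psi-\psi').$$
Take $\psi=v_1^2\varphi_1$, so that $\psi'\le2t_1\psi$. When we pass from $a_1$ to $a_2$, the right hand side increases by
$$(\Lambda_2-\Lambda_1)\psi+(N+2)(t_2-t_1)\big[(t_1+t_2)\psi-\psi'\big]>0 .$$
So $\tilde\varphi=\psi/v_2^2$ satisfies $(\cL_2+Nv_2^{-2})\tilde\varphi>\mu(a_1)\tilde\varphi$. As $\tilde\varphi$ and $\tilde\varphi'$ are bounded, $Q_2\tilde\varphi$ is an admissible test function, and $\mu(a_2)>\mu(a_1)$.

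As $D\to0$, the bound $\kappa(\kappa+D)$ in \eqref{mu0} tends to $\big(\frac{m-1}{N-2}\big)^2<1\le d$. For $\kappa=1$ we have $v=c$, $\varphi=1/c$ and $\mu=N-m>d$. So $a_*$ exists, and $\kappa<1$ at $a_*$. At this point Lemma \ref{L3} shows that $t$ is increasing and that $\ell<\kappa$. Then $\ell(\ell+D)=d\ge1$ gives $D+\ell>1$. Using $Q$ as a test function, we have also $\mu\ge(q-2)\cE(Q)/\|Q\|_2^2>(q-2)D^2/4$. The three inequalities
$$d<(N-1)\kappa(\kappa-j),\qquad\kappa<1,\qquad(q-2)D^2<4d$$
are equivalent to \eqref{bounds}. \qed

\section{Proof of Proposition \ref{P2}}

In this section $\kappa<1$. The assumption $a=a_*$ is used only after Lemma \ref{L5}.

\begin{lem}\label{L4}
The function $w=t/T=\zeta\rho$ is increasing and convex with respect to $\zeta\in(0,1)$.
\end{lem}

\begin{proof}
The monotonicity is given by Lemma \ref{L3}. Consider the affine functions
$$\tilde w=-\beta+(\beta+\gamma)\zeta,\qquad\beta>0,\quad0<\gamma\le\kappa .$$
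We claim that $w-\tilde w$ cannot take successively the signs $-,+,-$.

Let $\tilde v=s^{-\beta}c^{\beta+\gamma}$, so that $Y=v\tilde vT(\tilde w-w)$ in Lemma \ref{L2}. Near $r=0$ we have $w>\tilde w$. If $\gamma<\kappa$, the same holds near infinity. If $\gamma=\kappa$, then $Y$ is bounded at infinity, since \eqref{phi} gives $t'=O(v^{-2})$ and so $t-\kappa=O(v^{-2})$. Hence, if the claim were false, Lemma \ref{L2} would apply on three nodal intervals, and $\cK[\tilde v]'$ would take successively the signs $-,+,-$.

With $S=s^2$, we compute
$$\cK[\tilde v]=S^{-\beta-1}(1+S)^{\beta+\gamma-1}\big(\pi_0S^2+\pi_1S-\pi_2\big),$$
where $\pi_1\in\R$ and
$$\pi_0=(\kappa-\gamma)\big[2D-(N-2)(\kappa-\gamma)\big]\ge-(N-2)(1-\gamma)^2,\qquad\pi_2=(N-2)\beta^2+2(m-2)\beta .$$
So $\cK[\tilde v]'$ has the sign of
$$\gamma\pi_0S^3+\big[(1-\beta)\pi_0-(1-\gamma)\pi_1\big]S^2+\big[(2-\gamma)\pi_2-\beta\pi_1\big]S+(1+\beta)\pi_2 .$$
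This polynomial is positive at $S=0$, so it would have three positive roots. By Descartes' rule, its coefficients would alternate in sign. The first two would give $\pi_0<0$ and $(1-\gamma)\pi_1<\beta|\pi_0|$, hence $\pi_1<(1-\gamma)(N-2)\beta$. The third one would give $\pi_1>(2-\gamma)(N-2)\beta$. This contradiction proves the claim.

The slope $(\kappa-w)/(1-\zeta)$ is larger than $\kappa$, as $\rho<\kappa$. It tends to $\infty$ when $\zeta\to1$, as $\kappa-w\ge\kappa-t>v^{-2}/(2\kappa)$ by Lemma \ref{L3}. So the claim with $\gamma=\kappa$ shows that this slope is nondecreasing. Consequently, any secant line of the graph of $w$ has at $\zeta=1$ a value in $(0,\kappa]$. Its value at $\zeta=0$ is negative, since $w/\zeta$ is strictly increasing. The claim thus applies to every secant line. If $w_{\zeta\zeta}<0$ at some point, a secant through two nearby points would contradict it.
\end{proof}

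For a function $F$ of $r$, let $\varphi_F=F'-tF=v(F/v)'$ and
$$\cT F=(N-1)F''-(hF)'-\mu F,\qquad\cP F=\Big(\cL+\frac N{v^2}-\mu\Big)\varphi_F,\qquad\cW[F]=W\varphi^2\Big(\frac{\varphi_F}\varphi\Big)' .$$
Then $\cW[F]'=W\varphi\,\cP F$. Expanding $\cP F$ with \eqref{v} and \eqref{phi}, we find
\begin{equation}\label{PF1}
\cP F=F'''+hF''+(\Lambda-\mu)F'-t\,\cT F .
\end{equation}
Eliminating $F''$ and $F'''$ by means of $\cT F$, this becomes
\begin{equation}\label{PF2}
(N-1)\cP F=(\cT F)'+\big[NjT-(N-1)t\big]\cT F-g\,(TF-F')-\Gamma F',
\end{equation}
where, with $\omega_\infty$ given by \eqref{omega},
$$g=\frac{(m-1)(Nj-2)}{s^2}-Nj\mu,\qquad\Gamma=(N-m-1-j)\mu-\omega_\infty .$$

Let $\varepsilon=\frac{N-m-\mu}{N-1}$, and let $\tau$ be the positive root of $(N-1)\tau(\tau-j)=\mu$. By \eqref{mu0}, $\varepsilon>0$ and $j<\tau<\kappa$. Writing $F=sE$, we have
\begin{equation}\label{E}
\cT F=(N-1)s\big[E''+(2-j)TE'+\varepsilon E\big].
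\end{equation}
When $F>0$, put $\sigma_F=-TE'/E$, so that $F'/F=T(1-\zeta\sigma_F)$. Then
\begin{equation}\label{Ric}
\frac{\cT F}{(N-1)F}=\Psi(\zeta,\sigma_F)-\frac{\sigma_F'}T,\qquad\Psi(\zeta,\sigma)=\varepsilon-(3-j)\sigma+\zeta\sigma(1+\sigma).
\end{equation}
Notice that $\Psi_\zeta>0$ and $\Psi_\sigma<0$ for $0<\sigma\le1-j$, and that
\begin{equation}\label{Psi}
\Psi+2(1-\zeta)\sigma=(1-\zeta\sigma-j)(1-\sigma)-\frac\mu{N-1}.
\end{equation}

Let $F_0=sE_0$ be the solution of $\cT F_0=0$ with $E_0(0)=1$, $E_0'(0)=0$, and let $\sigma_0=\sigma_{F_0}$. We have $\Psi(0,\sigma_0(0))=0$ and $\Psi(\zeta,1-\tau)<0<\Psi(\zeta,0)$ for $\zeta<1$. So $\sigma_0$ stays in $(0,1-\tau)$, and $F_0$ stays positive. The function $Z=\sigma_0'/T$ solves $Z'=T\Psi_\sigma Z+\Psi_\zeta\zeta'$ with $Z(0)=0$. Thus $Z'>0$ wherever $Z\le0$, which forces $Z>0$. To summarize,
\begin{equation}\label{sig0}
0<\sigma_0<1-\tau<1-j,\qquad\sigma_0'=T\,\Psi(\zeta,\sigma_0)>0\quad\mbox{in }(0,\infty).
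\end{equation}

\begin{lem}\label{L5}
We have $\Gamma>0$ whenever $\kappa<1$.
\end{lem}

\begin{proof}
The number $\Gamma$ depends continuously on $a$. As $D\to0$, $\kappa$ tends to $\kappa_0=\frac{m-1}{N-2}<1$ and $\omega_\infty$ tends to $-j\kappa_0$. By \eqref{mu0}, $\liminf\Gamma\ge j\kappa_0(1-\kappa_0)>0$. So it suffices to show that $\Gamma$ never vanishes.

Suppose that $\Gamma=0$. We choose a solution $F=sE$ of $\cT F=0$ with $gE'\ge0$. If $m=2$, then $g<0$ and we take $F=F_0$. If $m\ge3$, then $g$ is decreasing and has a zero $r_1$, and we take $E(r_1)=1$, $E'(r_1)=0$. Then $E''(r_1)<0$. Moreover $E'$ has no other zero by Sturm's separation theorem, because $E'$ and $E_0'<0$ solve the same second order equation. In both cases \eqref{PF2} gives $(N-1)\cP F=sgE'\ge0$, so $\cW[F]$ is strictly increasing.

We show that $\cW[F]$ vanishes at both ends, which is absurd. At $0$ this is clear for $m=2$. For $m\ge3$, the indicial roots of $\cT$ are $1$ and $j$, so $\cW[F]=O(r^{m+j-3})$. At infinity $F,F',F''=O(e^{\tau r})$, so $\cW[F]=O(e^{(\tau-D-\ell)r})$. The operator $\cP$ tends to $(\p_r-\kappa)(\p_r+\ell)(\p_r-D-\ell)$ as $r\to\infty$. Applying the limit of \eqref{PF2} to $e^{\tau r}$, we get
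$$(N-1)(\tau-\kappa)(\tau+\ell)(\tau-D-\ell)=Nj\mu(1-\tau)>0 .$$
Since $\tau<\kappa$, this implies $\tau<D+\ell$, and the proof is complete.
\end{proof}

From now on $a=a_*$, so $\mu=d$ and $D+\ell>1$. We have $\varphi_A=\varphi$, $\cP A=0$ and $\cT A=B'-dA$. Write $\sigma=\sigma_A$ and $\chi=\zeta\sigma$. Then $\chi(0)=0$, and by \eqref{asy},
\begin{equation}\label{lim}
\chi\to1-\kappa,\qquad\frac{\cT A}A\to(N-1)\kappa(\kappa-j)-d>0\quad\mbox{as }r\to\infty .
\end{equation}

\medskip
{\bf Step 1: $0<\sigma\le\sigma_0$.} For $F=s$ and $F=F_0$, the function $\cW[F]$ vanishes at $0$ and at $\infty$, because $D+\ell>1$. Moreover
$$\frac FA=\frac{\int_0^r\varphi_Fv^{-1}}{\int_0^r\varphi v^{-1}},$$
so $F/A$ inherits the monotonicity of $\varphi_F/\varphi$.

By \eqref{PF1}, $\cP s=c\big[m+\Lambda-d-(N-1)\varepsilon w\big]$. So (S) gives $\cW[s]>0$. Hence $(s/A)'>0$, that is, $\sigma>0$.

For $F>0$ with $0<\sigma_F<1$, we write
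$$g\,(TF-F')+\Gamma F'=F'\cF_F,\qquad\cF_F=\Gamma+\frac{(\zeta g)\,\sigma_F}{1-\zeta\sigma_F}.$$
The function $\zeta g=(m-1)(Nj-2)(1-\zeta)-Njd\,\zeta$ has a negative slope in $\zeta$. This is clear for $m\ge3$, and for $m=2$ it follows from $Nj>1$ and $d\ge1$. At a zero of $\cF_F$ we have $g<0$ by Lemma \ref{L5}. Consequently,
\begin{equation}\label{cross}
\cF_F'<0\quad\mbox{at every point where }\cF_F=0\mbox{ and }\sigma_F'\ge0 .
\end{equation}
By \eqref{sig0} and \eqref{cross}, $(N-1)\cP F_0=-F_0'\cF_{F_0}$ changes sign at most once, from $-$ to $+$. So $\cW[F_0]\le0$, and $F_0/A$ is nonincreasing. This means that $\sigma\le\sigma_0$. In particular,
\begin{equation}\label{pos}
0<\chi<1-j,\qquad\Psi(\zeta,\sigma)\ge\Psi(\zeta,\sigma_0)>0 .
\end{equation}

\medskip
{\bf Step 2: $B'-dA\ge0$.} As $\cP A=0$, \eqref{PF2} reads
$$\big(s^{Nj}v^{1-N}\cT A\big)'=s^{Nj}v^{1-N}A'\cF_A .$$
Suppose that $\cT A<0$ on a maximal interval, which is bounded by \eqref{lim}. The function in the bracket vanishes at both ends, so $\cF_A$ is negative at some point of the interval and positive at a later one. But $\sigma'>0$ on this interval by \eqref{Ric} and \eqref{pos}. This contradicts \eqref{cross}.

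\medskip
{\bf Step 3: $\chi'\ge0$.} Otherwise there is $r_0$ with $\chi'(r_0)<0$ and $\chi(r_0)\ne1-\kappa$. Let $i=1-\chi(r_0)\in(j,1)$ and $F=s^i$. We have $(\log(F/A))'=T(\chi-1+i)$. From $\varphi_F=(F/A)\varphi+(F/A)'A$ it follows that
\begin{equation}\label{touch}
\cW[F]=W\varphi FT\chi'\quad\mbox{at the points where }\chi=1-i .
\end{equation}
By \eqref{PF1}, $\cW[F]'$ has the sign of
$$\Pi(\zeta)=\frac{\zeta\,\cP F}{TF}=L(\zeta)-w\,(e_1\zeta-e_0),$$
where $L$ is affine, $e_1=(N-1)(i-j)-d$ and $e_0=(N-1)(i-j)(1-i)>0$.

Let $r_1<r_0$ be the first point where $\chi=1-i$. By \eqref{Psi} and \eqref{pos},
$$e_1\zeta-e_0=(N-1)\zeta\big[\Psi(\zeta,\sigma)+2(1-\zeta)\sigma\big]>0\quad\mbox{at }r_1 .$$
So $e_1>0$ and $\zeta_0=e_0/e_1<\zeta(r_1)$. By Lemma \ref{L4}, $\Pi$ is concave on $[\zeta_0,1)$. On $(0,\zeta_0]$ it lies below its tangent line at $\zeta_0$, the difference being $e_1\big(w(\zeta)-w(\zeta_0)\big)(\zeta_0-\zeta)$.

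By \eqref{touch}, $\cW[F](r_1)\ge0>\cW[F](r_0)$. Hence $\Pi<0$ at some $r_2\in(r_1,r_0)$. On the other hand, $\Pi$ is positive somewhere beyond $r_0$. Indeed, if $i>\kappa$, then $\chi$ returns to the value $1-i$ by \eqref{lim}, and $\cW[F]\ge0$ at the first return. If $i<\kappa$, then $\Pi$ tends to $(i-\kappa)(i+\ell)(i-D-\ell)>0$ at infinity.

By concavity, $\Pi$ is therefore increasing and negative on $[\zeta_0,\zeta(r_2)]$. By the tangent line bound, it is negative on $(0,\zeta_0]$ as well. So $\cW[F]$ decreases on $(0,r_1]$. It is negative near $0$, where $\varphi_F'\sim i(i-1)r^{i-2}$. Thus $\cW[F](r_1)<0$, a contradiction.

\medskip
{\bf Conclusion.} Since $\chi'/(\zeta T)=\sigma'/T+2(1-\zeta)\sigma$, we deduce from \eqref{Ric}, \eqref{Psi}, \eqref{pos} and Step 3 that
$$\frac{B'-dA}A\le(N-1)(1-\chi-j)(1-\sigma)-d<(N-1)(1-\chi-j)-d(1-\chi)=\frac{B-dA'}{TA}.$$
Together with Step 2 and $T>1$, this proves the proposition. \qed

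\section{Proof of Proposition \ref{P3}}

{\bf Step 1: symmetry and decay.} We use polarization, see \cite{BS}. Consider a reflection of $M$ in a totally geodesic hypersurface of one of the factors. Let $\tilde u$ be the reflected function and $M_+$ one of the two sides. The function equal to $\max(u,\tilde u)$ in $M_+$ and to $\min(u,\tilde u)$ elsewhere is again an extremal, so it solves \eqref{EL}. By the strong maximum principle, $u-\tilde u$ is positive, negative or identically zero in $M_+$.

Let $(o,\theta_0)$ be a maximum point of $u$. If the reflection fixes this point, Hopf's lemma gives $u\equiv\tilde u$. If the point lies in $M_+$, then $u\ge\tilde u$ in $M_+$. Hence $u=u(r,z)$ with $u_r\le0$ and $u_z\ge0$, and $u$ is a smooth function of $(c,z)\in[1,\infty)\times[-1,1]$. The strong maximum principle gives $u_r<0$ for $r>0$. If $u_z\equiv0$, then $u=Q$ by Proposition \ref{P1}. Assume from now on that $u_z\not\equiv0$.

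Let $\Delta_i=\p_r^2+h\p_r+(1-z^2)\p_z^2-(d+2i)z\p_z$, which is the Laplacian of $\HH^m\times\Sp^{d+2i}$ acting on functions of $(r,z)$. Differentiating \eqref{EL}, we get
\begin{equation}\label{uz}
-\Delta_1u_z+(\lambda+d-pV)u_z=0,\qquad-\Delta_2u_{zz}+(\lambda+2d+2-pV)u_{zz}=p(p-1)V\frac{u_z^2}u .
\end{equation}
In particular $u_z>0$ everywhere.

If $\Omega$ is a rotation field of $\Sp^d$, then $\Omega u$ solves the linearized equation and has zero mean over $\Sp^d$. So $\psi=\langle(\Omega u)^2\rangle^{1/2}$ satisfies $-\Delta\psi+(\lambda+d-o(1))\psi\le0$ for large $r$. Since $(\alpha+\ell')(\alpha+\ell'-m+1)=\lambda+\ell'(\ell'+D)$, comparison gives $\psi\le Ce^{-(\alpha+\ell')r}$. By elliptic estimates, $\Omega u$ and its derivatives obey the same bound. This proves the last assertion of the proposition. It shows also that $u_z/u\to0$ uniformly as $r\to\infty$.

\medskip
{\bf Step 2: $u_{zz}>0$.} Let $L=-\Delta+\lambda-pV$, $\psi_1=\sqrt{1-z^2}\,u_z$ and $\psi_2=(1-z^2)u_{zz}$. In the open set $\{|z|<1\}\subset M$, \eqref{uz} reads
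$$\Big(L+\frac{d-1}{1-z^2}\Big)\psi_1=0,\qquad\Big(L+\frac{2d}{1-z^2}\Big)\psi_2>0 .$$
As $\psi_1>0$, the first operator is nonnegative on $H_0^1(\{|z|<1\})$. The negative part $\psi_2^-$ belongs to this space. Testing the second relation with it, we get $(d+1)\int_M(\psi_2^-)^2/(1-z^2)\le0$. So $u_{zz}\ge0$, and the inequality is strict by \eqref{uz}.

\medskip
{\bf Step 3: $(\log u)_{rz}\le0$.} The second variation at the minimizer $u$ gives
\begin{equation}\label{Poi}
\int_Mu^2|\nabla F|^2\ge(p-1)\min_{\beta\in\R}\int_MVu^2(F-\beta)^2\quad\mbox{whenever }uF\in H^1(M).
\end{equation}
We work on $M\times M$, with the variables $(r_1,z_1)$ and $(r_2,z_2)$. Put
$$u_1=u(r_1,z_1),\quad u_2=u(r_2,z_2),\quad u_+=u(r_1,z_2),\quad u_-=u(r_2,z_1),\quad\cD=u_1u_2-u_+u_-,$$
and define $V_1,V_2,V_\pm$ accordingly. We have to show that $\cD\le0$ in $O=\{r_1<r_2,\ z_1<z_2\}$. Notice that $\cD=0$ on $\p O$, and that $u_+>\max(u_1,u_2)$ in $O$. The exchange of the two spherical variables is an isometry of $M\times M$, so
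$$(-\Delta+2\lambda-V_1-V_2)\cD=(V_1+V_2-V_+-V_-)u_+u_- .$$

At a point of $O$ where $\cD>0$, let $u_*=u_1u_2/u_+$ and $V_*=\lambda_0u_*^{p-1}$. Then $u_-<u_*<\min(u_1,u_2)$. From $V_*V_+=V_1V_2$ we get $V_1+V_2-V_+\le V_*$. By the convexity of the $p$-th power, $(V_*-V_-)u_-\le(p-1)V_*(u_*-u_-)$. Therefore
\begin{equation}\label{sub}
(-\Delta+2\lambda-V_1-V_2)\cD\le(p-1)V_*\cD<(p-1)\min(V_1,V_2)\,\cD\quad\mbox{in }O\cap\{\cD>0\}.
\end{equation}
Define $F=\cD^+/(u_1u_2)$ in $O$. Extend it as an odd function under the exchange of the two copies of $M$, and by zero elsewhere. Then $u_1u_2F\in H^1(M\times M)$. If $F\not\equiv0$, testing \eqref{sub} with $\cD^+$ gives
\begin{equation}\label{strict}
\iint u_1^2u_2^2|\nabla F|^2<(p-1)\iint\min(V_1,V_2)\,u_1^2u_2^2F^2 .
\end{equation}

We prove the opposite inequality. Apply \eqref{Poi} in each variable, and let $M_\vartheta=\{V>\vartheta\}$. There are a function $F_1$ of the first point and a function $F_2$ of the second point such that
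\begin{align*}
\frac1{p-1}\iint u_1^2u_2^2|\nabla F|^2&\ge\iint u_1^2u_2^2\big[V_1(F-F_2)^2+V_2(F-F_1)^2\big]\\
&\ge\int_0^\infty d\vartheta\iint_{M_\vartheta\times M_\vartheta}u_1^2u_2^2\big[(F-F_2)^2+(F-F_1)^2\big].
\end{align*}
Being odd, $F$ has mean zero for the product measure $u_1^2u_2^2$ on $M_\vartheta\times M_\vartheta$. The Efron-Stein inequality says that, for a product probability measure, the variance is at most the sum of the averaged variances in each variable. So the inner integral is at least $\iint_{M_\vartheta\times M_\vartheta}u_1^2u_2^2F^2$. Integration in $\vartheta$ contradicts \eqref{strict}. Hence $\cD\le0$ in $O$.

\medskip
{\bf Step 4: $\Theta=zu_z/u$ is nondecreasing in $z\in[0,1]$.} Let $\xi=\log(u_z/u)$ and $X=z\xi_z$. Then
$$z\Theta_z=\Theta(1+X),\qquad X+\Theta=\frac{zu_{zz}}{u_z}\ge0\quad\mbox{for }z\ge0 .$$
Suppose that $X<-1$ somewhere in $\{z\ge0\}$. Since $\Theta\to0$ as $r\to\infty$ and $X=0$ for $z=0$, $X$ attains its minimum over $\{z\ge0\}$ at a point with $0<z\le1$. There we have
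$$X<-1,\quad\Theta>1,\quad X_r=0,\quad(1-z^2)X_z=0,\quad X_z\le0,\quad\Delta_1X\ge0 .$$
By \eqref{EL} and \eqref{uz},
$$-\Delta_1\xi-\xi_r^2-2\frac{u_r}u\xi_r-(z^{-2}-1)(X^2+2\Theta X)+2\Theta+d=(p-1)V .$$
Apply $z\p_z$, and use $z\p_z\Delta_1\xi=\Delta_1X-2\xi_{zz}$ and $z\p_z(u_r/u)=\Theta\xi_r$. At the minimum point we obtain
\begin{align*}
(p-1)^2V\Theta={}&-\Delta_1X+\frac2zX_z-2\Theta\xi_r^2+\frac{2X}{z^2}(X+2\Theta-1)\\
&-2(z^{-2}-1)\Theta X(1+X)+2\Theta(1+X).
\end{align*}
The left hand side is positive, while each term on the right is nonpositive. So $X\ge-1$, and the proof is complete. \qed

\section{Further remarks}

We recall the argument of \cite[Theorem 1.4]{CMN} which leads to Corollary \ref{cor}. For $\tilde f=|x|^\gamma f$, integration by parts gives
$$\int_{\R^n}|x|^{2\gamma}|y|^{2a}|\nabla f|^2dx=\int_{\R^n}|y|^{2a}\Big(|\nabla\tilde f|^2+\gamma(\gamma+2\alpha)\frac{\tilde f^2}{|x|^2}\Big)dx .$$
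For $\gamma\ge0$ the last term is nonnegative, and it tends to zero when a compactly supported $\tilde f$ is translated to infinity along $\{y=0\}$. So the best constant in \eqref{LY} is $C_a$, and Corollary \ref{cor} follows from Theorem \ref{main}.

\medskip
The identity \eqref{KW} shows where the case $k<n$ differs from the case $k=n$. For $m=1$, $v$ is a multiple of $\cosh\kappa r$, $A$ is a multiple of $\sinh\kappa r$, and $\mu=(N-1)\kappa^2$. The condition $\mu=d$ is the Felli-Schneider curve, on which $B'-dA\equiv0$ and $B-dA'=(N-n)A'$. The term $J$ is then absent from \eqref{KW}, and convexity in $z$ is the only property needed to give the integrand a sign. The total positivity and most of section 4 are needed to control $J$ when $m\ge2$.

\medskip
Three questions are not answered here. We do not compute $C_a$ for $a>a_*$. We do not treat \eqref{LY} with $\gamma<0$, where the hyperbolic invariance is lost. Finally, minimality is used in Steps 1 and 3 of section 5, so our proof does not classify all positive finite energy solutions of \eqref{EL} for $a\le a_*$, as \cite{DEL} does for $k=n$.

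\begin{thebibliography}{99}

\bibitem{BT} M. Badiale and G. Tarantello, A Sobolev-Hardy inequality with applications to a nonlinear elliptic equation arising in astrophysics. Arch. Ration. Mech. Anal. 163 (2002), 259-293.

\bibitem{BC} J. Bao and X. Chen, On the anisotropic Caffarelli-Kohn-Nirenberg type inequalities: existence, symmetry breaking region and symmetry of extremal functions. Commun. Contemp. Math. (2025).

\bibitem{BS} F. Brock and A.Yu. Solynin, An approach to symmetrization via polarization. Trans. Amer. Math. Soc. 352 (2000), 1759-1796.

\bibitem{CFMS} D. Castorina, I. Fabbri, G. Mancini and K. Sandeep, Hardy-Sobolev extremals, hyperbolic symmetry and scalar curvature equations. J. Differential Equations 246 (2009), 1187-1206.

\bibitem{CMN} G. Cora, R. Musina and A.I. Nazarov, Hardy-Sobolev inequalities involving mixed radially and cylindrically symmetric weights. Preprint arXiv:2506.14618 (2025).

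\bibitem{DEL} J. Dolbeault, M.J. Esteban and M. Loss, Rigidity versus symmetry breaking via nonlinear flows on cylinders and Euclidean spaces. Invent. Math. 206 (2016), 397-440.

\bibitem{ES} B. Efron and C. Stein, The jackknife estimate of variance. Ann. Statist. 9 (1981), 586-596.

\bibitem{FLZ} S. Fan, G.-D. Li and J. Zhang, Symmetry and symmetry breaking for the general-$p$ Caffarelli-Kohn-Nirenberg inequality. Preprint arXiv:2611.38792 (2026).

\bibitem{FS} V. Felli and M. Schneider, Perturbation results of critical elliptic equations of Caffarelli-Kohn-Nirenberg type. J. Differential Equations 191 (2003), 121-142.

\bibitem{GM} M. Gazzini and R. Musina, Hardy-Sobolev-Maz'ya inequalities: symmetry and breaking symmetry of extremal functions. Commun. Contemp. Math. 11 (2009), 993-1007.

\bibitem{GM2} M. Gazzini and R. Musina, On a Sobolev-type inequality related to the weighted $p$-Laplace operator. J. Math. Anal. Appl. 352 (2009), 99-111.

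\bibitem{HY} X. Huang and D. Ye, On sharp anisotropic Hardy inequalities. Preprint arXiv:2411.12322 (2024).

\bibitem{Ka} S. Karlin, Total positivity, Vol. I. Stanford University Press (1968).

\bibitem{KW} J.L. Kazdan and F.W. Warner, Scalar curvature and conformal deformation of Riemannian structure. J. Differential Geom. 10 (1975), 113-134.

\bibitem{LY} Y. Li and X. Yan, Asymptotic stability of homogeneous solutions of incompressible stationary Navier-Stokes equations. J. Differential Equations 297 (2021), 226-245.

\bibitem{LY2} Y. Li and X. Yan, Anisotropic Caffarelli-Kohn-Nirenberg type inequalities. Adv. Math. 419 (2023), paper No. 108958.

\bibitem{LM} D. Lin and X.-N. Ma, Best constant and extremal functions for a class Hardy-Sobolev-Maz'ya inequalities. Preprint arXiv:2412.09033 (2024).

\bibitem{MS} G. Mancini and K. Sandeep, On a semilinear elliptic equation in $\HH^n$. Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008), 635-671.

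\bibitem{Ma} V. Maz'ya, Sobolev spaces with applications to elliptic partial differential equations. Second edition, Springer (2011).

\bibitem{Mu} R. Musina, Ground state solutions of a critical problem involving cylindrical weights. Nonlinear Anal. 68 (2008), 3972-3986.

\bibitem{MN} R. Musina and A.I. Nazarov, Hardy type inequalities with mixed cylindrical-spherical weights: the general case. Preprint arXiv:2411.08585 (2024).

\bibitem{SSW} S. Secchi, D. Smets and M. Willem, Remarks on a Hardy-Sobolev inequality. C. R. Math. Acad. Sci. Paris 336 (2003), 811-815.

\bibitem{SW} N. Shioji and K. Watanabe, A generalized Poho\v{z}aev identity and uniqueness of positive radial solutions of $\Delta u+g(r)u+h(r)u^p=0$. J. Differential Equations 255 (2013), 4448-4475.

\bibitem{TT} A. Tertikas and K. Tintarev, On existence of minimizers for the Hardy-Sobolev-Maz'ya inequality. Ann. Mat. Pura Appl. 186 (2007), 645-662.

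\end{thebibliography}
\end{document}
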